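\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cont}{\mathcal{C}}
\newcommand{\pol}{\mathcal{P}}
\newcommand{\loc}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rea}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Polynomially convex embeddings of polyhedra]{Polynomially convex embeddings of $n$-dimensional polyhedra in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polynomially convex compact set in $\C^n$ has no cohomology in degree $n$. We prove the converse, up to homeomorphism, for all $n$-dimensional polyhedra, $n\geq 3$: if $H^n(X;\Z)=0$, then $X$ embeds in $\C^n$ as a set on which every continuous function is a uniform limit of holomorphic polynomials. This determines the exact number of generators of the Banach algebra $\cont(X)$ for every compact polyhedron of dimension other than two. We also show that such embeddings cannot in general be obtained by small perturbations, and that the criterion fails for arbitrary compacta. The recently announced solution of Whitehead's asphericity problem implies that it fails for $n=2$.
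\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec_intro}

The algebra $\cont(X)$ of continuous complex-valued functions on a compact space $X$ \emph{has $n$ generators} if the holomorphic polynomials in some $f_1,\dots,f_n\in\cont(X)$ are dense in it. Equivalently, $X$ is homeomorphic to a set $K\subset\C^n$ on which polynomials approximate all continuous functions. Such a set is polynomially convex. When $n=1$, Lavrentiev's theorem describes these sets topologically. For general $n$ there is a classical necessary condition: a polynomially convex $K\subset\C^n$ satisfies $\check H^n(K;\Z)=0$. See Browder~\cite{Br61} for complex coefficients, and Andreotti--Narasimhan~\cite{AN62} and Forstneri\v c~\cite{Fo94} for the integral statement.

A closed $m$-manifold therefore needs at least $m+1$ generators. Vodovoz and Zaidenberg~\cite{VZ71} proved in 1971 that $m+1$ generators suffice for every $m$-dimensional compact polyhedron. For smooth generators on manifolds, Gupta and Shafikov~\cite{GS17} went below the bound $\lfloor 3m/2\rfloor$ given by totally real embeddings, and later reached $\lfloor 5m/4\rfloor$ for $m\geq4$ in~\cite{GS25}. Arosio, Samuelsson Kalm and Wold~\cite{ASW25} obtained $m+1$ for $m\leq 11$.

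All of these constructions place a space in $\C^n$ with $n$ larger than its dimension. This paper concerns the remaining case, that of an $n$-dimensional space in $\C^n$. Our principal result is that, for polyhedra and their closed subsets, the classical obstruction is the only one.

\begin{theorem}\label{thm_main}
Let $n\geq 3$, and let $X$ be a compact polyhedron of dimension at most $n$, or any closed subset of such a polyhedron. The following are equivalent.
\begin{enumerate}
\item $\check H^n(X;\Z)=0$.
\item $X$ is homeomorphic to a polynomially convex subset of $\C^n$.
\item $\cont(X)$ has $n$ generators.
\end{enumerate}
\end{theorem}

The closest earlier result is due to Cieliebak and Eliashberg~\cite{CE15}: for $n\geq3$, a smoothly bounded compact domain in $\C^n$ that has handles of index at most $n$ and no integral cohomology in degree $n$ is isotopic to a polynomially convex domain. This realizes the homotopy type of a polyhedron, whereas generators of $\cont(X)$ require its homeomorphism type. If $X$ collapses onto an $(n-1)$-dimensional subpolyhedron, then (3) can be deduced from Melikhov--Zaj\k ac~\cite{MZ13}, who embed such an $X$ in a product of $n$ trees. They also show that no other polyhedra admit piecewise linear embeddings in such products. Theorem~\ref{thm_main} has no restriction on the fundamental group or on the local structure. It applies, for instance, to contractible polyhedra without free faces.

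Our proof uses the flexible Weinstein structures of Cieliebak--Eliashberg~\cite{CE12} and the loose Legendrians of Murphy~\cite{Mu12}. We place the whole $(n-1)$-skeleton of $X$ in one regular level set of a strictly plurisubharmonic function. Each $n$-simplex starts as the stable disk of a critical point at a higher level. It then descends through Legendrian spheres, which converge to its prescribed boundary. A convexity criterion for sets with Legendrian slices (Proposition~\ref{prop_slices}) finishes the argument. The resulting embedding is topological, and the image of each open $n$-simplex is a smooth totally real manifold.

Theorem~\ref{thm_main} decides when the bound of Vodovoz and Zaidenberg is attained.

\begin{cor}\label{cor_gen}
Let $X$ be a compact polyhedron of dimension $n\geq1$, $n\neq2$. The least number of generators of $\cont(X)$ is $n$ if $H^n(X;\Z)=0$, and is $n+1$ otherwise.
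\end{cor}

Thus this number can be read off from the Smith normal form of the top boundary matrix of a triangulation. The corollary covers, in particular, compact semialgebraic and subanalytic sets.

Dimension two is a true exception. The next statement relies on the proof of Whitehead's asphericity conjecture in the recent preprint of Bartholdi, Ionin, Kuzminskiy and Mikhailov~\cite{BIKM}. Nothing else in this paper depends on that work.

\begin{prop}\label{prop_two}
A connected compact polyhedron that is homeomorphic to a polynomially convex subset of $\C^2$ is aspherical. Consequently, there is an acyclic $2$-dimensional polyhedron $X$ for which $\cont(X)$ needs three generators.
\end{prop}

In~\cite{GS17}, polynomial convexity is achieved by a small perturbation of a given embedding. Our last result shows that this is impossible in the setting of Theorem~\ref{thm_main}, and also that the theorem needs some finiteness assumption on $X$. Both facts come from cohomology with local coefficients.

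\begin{theorem}\label{thm_rigid}
Let $n\geq3$.
\begin{enumerate}
\item There is an $n$-dimensional compact polyhedron $T$ with $H^n(T;\Z)=0$, and an embedding $e:T\to\C^n$, such that no embedding sufficiently close to $e$ in the uniform norm has polynomially convex image.
\item There is an $n$-dimensional compact set $X\subset\C^n$ with $\check H^n(X;\Z)=0$ that is not homeomorphic to any polynomially convex subset of $\C^n$, although $\cont(X')$ has $n$ generators for every finite union $X'$ of components of $X$.
\end{enumerate}
\end{theorem}

We do not obtain a characterization for $2$-dimensional polyhedra, or for general compacta.

\section{Background material}\label{sec_back}

This section fixes the notation and states the known results that we use.
\begin{itemize}
\item $\B$ is the open unit ball of $\C^n$, and p.s.h.\ stands for plurisubharmonic.
\item $\widehat K$ is the polynomial hull of a compact set $K\subset\C^n$, and $\pol(K)$ is the closure in $\cont(K)$ of the holomorphic polynomials.
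\item A compact polyhedron is a space homeomorphic to a finite simplicial complex.
\item $\check H^*$ is \v Cech cohomology, and smooth means $\cont^\infty$.
\end{itemize}

We need three facts from function theory; a general reference is~\cite{St07}.

\begin{itemize}
\item[(A)] (Rossi's local maximum principle.) If $Y$ is the closure of $\widehat K\setminus K$, then $Y$ is contained in the polynomial hull of $Y\cap K$. A smooth strictly p.s.h.\ function, defined near a point of $\widehat K\setminus K$, cannot have a local maximum on $\widehat K$ at that point.
\item[(B)] (O'Farrell--Preskenis--Walsh~\cite{OPW84}, with the Oka--Weil theorem.) Let $K$ be polynomially convex and $K_0\subset K$ be closed. If $\pol(K_0)=\cont(K_0)$ and $K\setminus K_0$ is a smooth totally real submanifold, then $\pol(K)=\cont(K)$.
\item[(C)] Let $D$ be a smoothly bounded strictly pseudoconvex domain with polynomially convex closure. If $E$ is a finite union of compact subsets of smooth complex-tangential submanifolds of $\partial D$, then $\pol(E)=\cont(E)$.
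\end{itemize}
For (C), each of the compact sets is a peak-interpolation set for the algebra $A(D)$ by Rudin~\cite{Ru78}, and hence so is their union. Moreover, $A(D)=\pol(\overline D)$ by the Henkin--Kerzman--Lieb and Oka--Weil theorems.

Let $(M,\xi)$ be a contact manifold of dimension $2n-1\geq5$, and let $\Lambda$ be an $(n-1)$-manifold. A \emph{formal Legendrian embedding} is a smooth embedding $f:\Lambda\to M$ together with a family of injective bundle maps $F^s:T\Lambda\to TM$ over $f$, $s\in[0,1]$, such that $F^0=df$ and $F^1$ takes each fibre to a Lagrangian subspace of $\xi$. It is \emph{genuine} where $F^s\equiv df$. We often omit $F^s$ from the notation. A path of formal Legendrian embeddings is a \emph{formal isotopy}. A Legendrian submanifold is \emph{loose} if each component has a \emph{loose chart}, i.e., a Darboux chart that misses the other components and meets this one in Murphy's standard model; see~\cite{Mu12} or~\cite[Chapter~7]{CE12}. The shape of the model will play no role.

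A \emph{Weinstein domain} is a compact symplectic manifold $(W^{2n},\omega)$ with a Liouville field $Z$ that is gradient-like for a Morse function $\varphi$, whose maximal level set is regular and equals $\partial W$. The form $\iota_Z\omega$ defines a contact structure on each regular level set, and vanishes on the stable manifolds of the critical points. Following the trajectories of $Z$ between regular levels preserves the contact structures. A strictly p.s.h.\ Morse function $\varphi$, with its K\"ahler form and gradient, gives an example. In this case $\iota_Z\omega=-d\varphi\circ i$, so the contact planes are the complex tangent spaces of the level sets.

A Weinstein domain is \emph{subcritical} if all indices are less than $n$. Subcritical domains are \emph{flexible}, and so are the domains obtained from them by attaching Weinstein $n$-handles along a loose Legendrian link. We use two theorems of Cieliebak and Eliashberg.

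\begin{itemize}
\item[(D)] (\cite[Chapter~14]{CE12}.) Two flexible Weinstein structures on a domain of dimension $2n\geq6$ are Weinstein homotopic if their symplectic forms are homotopic as nondegenerate $2$-forms.
\item[(E)] (\cite[Theorem~15.1]{CE12}, applied to the ball.) Let $(\omega,Z,\varphi)$ be a Weinstein structure on $\overline\B$ that is Weinstein homotopic to the one given by $|z|^2$. Then, after composing $\varphi$ with an increasing diffeomorphism of $\R$ and transporting the structure by a diffeomorphism of $\overline\B$, the following holds. The function $\varphi$ is strictly p.s.h., and $(\omega,Z,\varphi)$ is joined to the K\"ahler Weinstein structure of $\varphi$ by a path of Weinstein structures \emph{with the fixed function} $\varphi$.
\end{itemize}

Finally, we recall the standard Morse-theoretic argument of~\cite{AN62,Fo94}, since we need it with local coefficients.

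\begin{lemma}\label{lem_morse}
Let $K\subset\C^n$ be polynomially convex, and let $\Omega\supset K$ be a pseudoconvex open set. Then $K$ has a basis of compact, smoothly bounded, strictly pseudoconvex neighbourhoods $W$ such that, up to homotopy, $\Omega$ is obtained from $W$ by attaching cells of dimension at most $n$. For every local system $\loc$ on $\Omega$, the restriction $H^n(\Omega;\loc)\to\check H^n(K;\loc)$ is surjective.
\end{lemma}

\begin{proof}
There is a smooth p.s.h.\ function $v\geq0$ on $\C^n$ that vanishes exactly on $K$ and is strictly p.s.h.\ elsewhere~\cite[Theorem~1.3.8]{St07}. By adding a convex nondecreasing function of a p.s.h.\ exhaustion of $\Omega$, we keep these properties and make $v$ exhaust $\Omega$. Let $W=\{v\leq\eps\}$ for a small regular value $\eps>0$, and perturb $v$ to be Morse outside $W$. Its critical points there have index at most $n$, which gives the first claim. Hence $H^{n+1}(\Omega,W;\loc)=0$, and $H^n(\Omega;\loc)\to H^n(W;\loc)$ is surjective. Now pass to the direct limit over $W$.
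\end{proof}

\section{Proof of Theorem~\ref{thm_main} and Corollary~\ref{cor_gen}}\label{sec_main}

We start with the convexity criterion. It is related to Eliashberg's theorem on pseudoconvex neighbourhoods of attached disks~\cite[Chapter~8]{CE12}, and to Rosay's treatment of such questions by the local maximum principle~\cite{Ro06}. What matters for us is that nothing is assumed about the way $L$ approaches $K_0$.

\begin{prop}\label{prop_slices}
Let $\varphi$ be a smooth strictly p.s.h.\ function on $\B$, let $K\subset\B$ be compact, and let $a\in\R$. Suppose that
\begin{enumerate}
\item $K_0=K\cap\{\varphi\leq a\}$ satisfies $\pol(K_0)=\cont(K_0)$, and
\item $L=K\cap\{\varphi>a\}$ is a smooth totally real $n$-dimensional submanifold without boundary, and there is a smooth real function $\beta$ on $L$ with
\begin{equation}\label{eq_beta}
d\varphi(iv)=\beta\,d\varphi(v),\qquad v\in TL.
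\end{equation}
\end{enumerate}
Then $K$ is polynomially convex and $\pol(K)=\cont(K)$.
\end{prop}

\begin{proof}
By (B), it is enough to prove polynomial convexity. Suppose that the closure $Y\subset\B$ of $\widehat K\setminus K$ is nonempty, and let $c=\max_Y\varphi$. If $c\leq a$, then $Y\cap K\subset K_0$, and (A) gives $Y\subset\widehat{K_0}=K_0$, which is absurd. So $c>a$. By (A), the maximum is attained at a point $p$ of the compact set $C=L\cap\{\varphi=c\}$. We will show that $Y\subset L$ near $p$, contradicting the definition of $Y$.

Near $C$, the function $\rho=\dist^2(\cdot,L)$ is smooth and strictly p.s.h. Extend $(\varphi-c)|_L$ to a smooth complex-valued function $h$ near $C$ such that $\bar\partial h$ vanishes to infinite order on $L$ (see~\cite{HW68}). Extend $\beta$ to a smooth real function with $d\beta(iv)=0$ for $v\in TL$. Set
\[
q=\varphi-c-\rea h-\beta\ima h .
\]
For $v\in TL$ we have $dh(v)=d\varphi(v)$ and $dh(iv)=i\,d\varphi(v)$. By \eqref{eq_beta}, both $q$ and $dq$ therefore vanish on $L$.

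The Levi forms of $\rea h$ and $\ima h$ vanish on $L$. The Levi form of $\beta\ima h$ vanishes at every $v\in TL$, because $\ima h=0$, $d(\ima h)(v)=0$ and $d\beta(iv)=0$. Thus, for $0\neq v\in TL$, the real Hessians satisfy
\[
D^2q(iv,iv)=D^2q(v,v)+D^2q(iv,iv)=D^2\varphi(v,v)+D^2\varphi(iv,iv)>0.
\]
Since $iTL$ is complementary to $TL$, Taylor's formula gives $q\geq\kappa\rho$ on $\overline U$, for some $\kappa>0$ and some neighbourhood $U\Subset\{\varphi>a\}$ of $C$. We take $U$ so small that $\rho$ is strictly p.s.h.\ on $\overline U$. With $b=\max_{\overline U}|\beta|$, we get
\begin{equation}\label{eq_key}
\kappa\rho+\rea h\leq b\,|\ima h|\qquad\text{on } Y\cap\overline U.
\end{equation}
In particular, $\rho\leq b'|h|$ on $Y\cap\overline U$, where $b'=(b+1)/\kappa$. The zeros of $h$ in $Y\cap\overline U$ thus lie in $L$, and hence in $C$. It follows that, for small $s>0$, the set
\[
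Y_s=\{z\in Y\cap U:|h(z)|\leq s\}
\]
is a compact neighbourhood of $p$ in $Y$. By \eqref{eq_key}, the function $h/s$ maps $Y_s$ into
\[
S=\{\zeta\in\C:|\zeta|\leq1,\ \rea\zeta\leq b\,|\ima\zeta|\}.
\]

The function $G(\zeta)=\zeta/(\frac1{10}-\zeta)$ is holomorphic near $S$, is real on $S\cap\R$, and satisfies $|G+1|\leq\frac19$ on the unit circle. Choose a smooth function $\chi\geq0$ on $\R$ that vanishes near $0$, with $\chi''\leq2$, and with $\chi\geq\frac1{10}$ on $(-\infty,-\frac89]$. Then
\[
u=(\ima G)^2-\chi(\rea G)
\]
is smooth and subharmonic near $S$. Moreover, $u\leq0$ on $S\cap\R$, $u\leq-\frac1{20}$ on the unit circle, and $u\geq0$ near $0$. Consider
\[
\Psi=\rho+20\,b's\,u(h/s).
\]
The Levi form of $s\,u(h/s)$ is nonnegative up to terms that contain $\bar\partial h$ or its first derivatives. On $Y_s$ these terms are $O(s^{-1}\rho^2)=O(s)$. So we may fix $s$ for which $\Psi$ is strictly p.s.h.\ near $Y_s$.

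On $Y_s\cap K\subset L$, we have $\rho=0$ and $h$ is real, so $\Psi\leq0$. On $Y_s\cap\{|h|=s\}$, we have $\Psi\leq b's-b's=0$. By (A), $\Psi\leq0$ on all of $Y_s$. Since $u(h/s)\geq0$ near $p$, we conclude that $\rho=0$ on $Y$ near $p$, as claimed.
\end{proof}

The Legendrian slices will come from the following lemma, which is proved in Section~\ref{sec_app}.

\begin{lemma}\label{lem_leg}
Let $M$ be a closed contact manifold of dimension $2n-1\geq5$, let $\Lambda$ be a closed $(n-1)$-manifold, and let $f_t:\Lambda\to M$, $t\in(0,1]$, be a smooth family of formal Legendrian embeddings. Then there is a smooth family of Legendrian embeddings $g_t:\Lambda\to M$, $t\in(0,1]$, such that $g_1$ is loose, $g_t=g_1$ for $t$ near $1$, and
\[
\lim_{t\to0}\ \max_{x\in\Lambda}\dist\big(g_t(x),f_t(x)\big)=0.
\]
\end{lemma}

Next, we extract from (D) and (E) the function to which Proposition~\ref{prop_slices} will be applied. Completing a handlebody to a flexible ball is also the strategy of~\cite{CE15}; here we keep track of the attaching link.

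\begin{prop}\label{prop_real}
Let $W_0$ be a subcritical Weinstein domain of dimension $2n\geq6$ that is homotopy equivalent to a wedge of $(n-1)$-spheres. Let $\Lambda_1,\dots,\Lambda_q\subset\partial W_0$ be a loose Legendrian link of standard spheres that represents a basis of $H_{n-1}(W_0;\Z)$. Then there exist
\begin{itemize}
\item a smooth strictly p.s.h.\ function $\varphi$ on $\overline\B$, and a regular value $c$ with $\{\varphi\leq c\}\subset\B$,
\item a contactomorphism $\psi:\partial W_0\to\{\varphi=c\}$, and
\item critical points of $\varphi$ whose stable manifolds meet $\{\varphi\geq c\}$ in disjoint closed $n$-disks $\Delta_1,\dots,\Delta_q\subset\B$ with $\partial\Delta_l=\psi(\Lambda_l)$.
\end{itemize}
\end{prop}

\begin{proof}
Attach Weinstein handles to $W_0$ along the link, with all new critical points on one level. The resulting domain $W$ is flexible, simply connected and acyclic. Its boundary is simply connected, since $W$ is built from $\partial W$ with handles of index at least $n\geq3$. By the $h$-cobordism theorem, we may identify $W$ with $\overline\B$, preserving orientation.

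Nondegenerate $2$-forms on a ball that induce the same orientation are homotopic. So (D) and (E) apply. We obtain a path of Weinstein structures $(\omega_s,Z_s,\varphi)$, $s\in[0,1]$, from the structure of $W$ to the K\"ahler structure of a strictly p.s.h.\ function $\varphi$ on $\overline\B$. Here $\partial W_0$ is a regular level set $\{\varphi=c\}$.

Only one critical level lies above $c$. Hence, for every $s$, the stable manifolds of its $q$ critical points meet $\{\varphi\geq c\}$ in disjoint closed disks. Their boundaries depend smoothly on $s$, and are Legendrian for the contact structure $\ker(\iota_{Z_s}\omega_s)$ on $\{\varphi=c\}$. For $s=0$ they are the $\Lambda_l$. Gray's stability theorem and the Legendrian isotopy extension theorem (see~\cite{Ge08}) now give $\psi$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm_main}.}
The implication $(3)\Rightarrow(2)$ is standard, and $(2)\Rightarrow(1)$ is Lemma~\ref{lem_morse} with $\Omega=\C^n$. We prove $(1)\Rightarrow(3)$.

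We may assume that $X$ is a finite simplicial complex. Indeed, $X$ is the intersection of compact polyhedra $X_1\supset X_2\supset\cdots$ of dimension at most $n$, each a subpolyhedron of $X_1$. The restrictions $H^n(X_1;\Z)\to H^n(X_k;\Z)$ are surjective for dimensional reasons. Their direct limit is zero and $H^n(X_1;\Z)$ is finitely generated, so $H^n(X_k;\Z)=0$ for large $k$. Generators of $\cont(X_k)$ restrict to generators of $\cont(X)$.

Let $A$ be the $(n-1)$-skeleton of $X$, and let $\sigma_1,\dots,\sigma_r$ be its $n$-simplices.

\smallskip
\noindent\emph{Step 1. The skeleton in a contact manifold.}
Let $m\geq2$ be at least the number of simplices of $A$, and set
\[
V=\{z\in\C^n:z_1^m+\dots+z_n^m=1\},\qquad J=\{z\in V:z_k^m\in[0,1],\ 1\leq k\leq n\}.
\]
The set $J$ is the join of $n$ copies of the set of $m$-th roots of unity. It is an $(n-1)$-dimensional complex, homotopy equivalent to a wedge of $(n-1)$-spheres. By Pham's lemma, it is a deformation retract of $V$; see~\cite[\S9]{Mi68}.

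Assign distinct $m$-th roots of unity $\zeta_\tau$ to the simplices $\tau$ of $A$. A point of the barycentric subdivision of $A$ is a convex combination $\sum b_\tau\hat\tau$ of barycentres of simplices of distinct dimensions. Send it to the point of $J$ whose coordinate with index $\dim\tau+1$ is $\zeta_\tau b_\tau^{1/m}$, and whose other coordinates are zero. This identifies $A$ with a subcomplex of $J$.

Take $R^2$ larger than $n$ and than the finitely many critical values of $|z|^2$ on $V$. Let
\[
W_0=\{(z,w)\in V\times\C:|z|^2+|w|^2\leq R^2\},\qquad M=\partial W_0.
\]
At each critical point of $|z|^2+|w|^2$, the Hessian has at least $(n-1)+2$ positive eigenvalues. A small Morse perturbation supported near the critical set therefore makes $W_0$ a subcritical Weinstein domain. The embedding
\[
j:J\to M,\qquad j(z)=\big(z,\sqrt{R^2-|z|^2}\,\big),
\]
is a homotopy equivalence when viewed as a map to $W_0$. It takes each closed simplex of $J$ into a smooth manifold of the form
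\[
\Big\{(\zeta_1x_1,\dots,\zeta_nx_n,w)\in M:\ x\in\R^n,\ w>0\Big\},\qquad \zeta_k^m=1.
\]
These manifolds are Legendrian, since they lie in Lagrangian linear subspaces of $\C^{n+1}$, on which the standard Liouville form vanishes.

\smallskip
\noindent\emph{Step 2. A homology basis.}
Since $H^n(X;\Z)=0$, the map $H^{n-1}(A;\Z)\to H^n(X,A;\Z)=\Z^r$ is surjective. It is given by evaluation on the cycles $\partial\sigma_l$. The restriction $H^{n-1}(J;\Z)\to H^{n-1}(A;\Z)$ is also surjective, as $\dim J=n-1$. So the classes $[\partial\sigma_1],\dots,[\partial\sigma_r]$ form a basis of a direct summand of the free abelian group $H_{n-1}(J;\Z)$.

Complete them to a basis with $q$ elements. By the Hurewicz theorem, the added elements are represented by piecewise linear maps of spheres into $J$. Let
\[
\Lambda=S_1\cup\dots\cup S_q\subset\R^{n+1},\qquad S_l=S^{n-1}\times\{l\}.
\]
We obtain a continuous semialgebraic map $\alpha:\Lambda\to M$ that represents a basis of $H_{n-1}(W_0;\Z)$, and maps $S_l$ homeomorphically onto $j(\partial\sigma_l)$ for $l\leq r$.

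\smallskip
\noindent\emph{Step 3. A Legendrian isotopy converging to $\alpha$.}
We first find a smooth isotopy. By Efroymson's approximation theorem~\cite[\S8.8]{BCR}, there is a smooth semialgebraic family of maps $\alpha_\eps:\Lambda\to\C^{n+1}$, $0<\eps<1$, with $|\alpha_\eps-\alpha|<\eps$. Let $\pi$ be the nearest-point retraction onto the algebraic manifold $M$. Consider the small pairs $(\eps,\ell)$, where $\eps>0$ and $\ell:\R^{n+1}\to\C^{n+1}$ is affine, for which $\pi\circ(\alpha_\eps+\ell):\Lambda\to M$ is an embedding. They form a semialgebraic set.

Since $\dim M=2\dim\Lambda+1$, transversality shows that, for each small $\eps$, almost every small $\ell$ has this property. Thus $(0,0)$ lies in the closure of our set. The curve selection lemma~\cite[\S8.1]{BCR} gives a smooth family of embeddings $f_t:\Lambda\to M$, $t\in(0,1]$, that converges uniformly to $\alpha$ as $t\to0$.

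The contact structure $\xi$ of $M$ is stably trivial as a complex bundle, because $V$ is a regular level set of a holomorphic function. So is $T\Lambda\otimes\C$. Stably trivial complex bundles of rank $n-1$ on $S^{n-1}$ are trivial, and hence $T\Lambda\otimes\C\cong f_1^*\xi$. A unitary isomorphism restricts to a Lagrangian monomorphism $T\Lambda\to\xi$. This is homotopic to $df_1$ through monomorphisms into $TM$, as the manifold of $(n-1)$-frames in $\R^{2n-1}$ is $(n-1)$-connected. So $f_1$ is a formal Legendrian embedding. By homotopy lifting, the formal data extend over the family $f_t$.

Lemma~\ref{lem_leg} now gives Legendrian embeddings $g_t:\Lambda\to M$ that converge uniformly to $\alpha$ as $t\to0$. Put $g_0=\alpha$.

\smallskip
\noindent\emph{Step 4. The embedding.}
The link $g_1$ is loose and homotopic to $\alpha$. So Proposition~\ref{prop_real} applies with $\Lambda_l=g_1(S_l)$, and provides $\varphi$, $c$, $\psi$ and the disks $\Delta_l$. Choose $a<c$ so that $[a,c]$ contains no critical value. For $t\in[0,1]$, let
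\[
\psi_t:M\to\{\varphi=a+t(c-a)\}
\]
be the contactomorphism obtained by composing $\psi$ with transport along gradient lines. Define
\[
K=\psi_0(j(A))\ \cup\ \bigcup_{l=1}^r\Big(\{\psi_t(g_t(x)):x\in S_l,\ 0<t\leq1\}\cup\Delta_l\Big).
\]

To see that $K$ is homeomorphic to $X$, write $\sigma_l$ as the union of a collar $S_l\times[0,1]$ and an inner disk, where $(x,0)$ is the point $j^{-1}(\alpha(x))$ of $\partial\sigma_l$. Map $A$ by $\psi_0\circ j$, and the collar by $(x,t)\mapsto\psi_t(g_t(x))$. Map the inner disk homeomorphically onto $\Delta_l$, extending the map on its boundary. The resulting surjection $X\to K$ is continuous because $g_t\to\alpha$ uniformly. It is injective because different values of $t$ correspond to different levels of $\varphi$, and each $g_t$, $t>0$, is injective on all of $\Lambda$. So it is a homeomorphism.

It remains to check the hypotheses of Proposition~\ref{prop_slices}. The compact set $\{\varphi\leq a\}$ is polynomially convex, being a sublevel set of a p.s.h.\ function on a ball. By Step~1, $K_0=\psi_0(j(A))$ is a finite union of compact subsets of Legendrian submanifolds of its boundary. So $\pol(K_0)=\cont(K_0)$ by (C).

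Since $g_t=g_1$ for $t$ near $1$, the upper end of each collar lies in the stable manifold that contains $\Delta_l$. Thus $L=K\setminus K_0$ is a smooth $n$-manifold. On the stable manifolds, $d\varphi\circ i$ vanishes; they are Lagrangian, hence totally real, and \eqref{eq_beta} holds there with $\beta=0$.

On the collars, $d\varphi|_L$ has no zeros, and its kernel is Legendrian in the level set. So $d\varphi\circ i$ vanishes on this kernel, and \eqref{eq_beta} holds with a unique smooth $\beta$. The kernel spans the complex tangent space of the level set over $\C$, and $TL$ contains a vector outside that space. Hence the collars are totally real as well.

Proposition~\ref{prop_slices} gives $\pol(K)=\cont(K)$, which is (3).
\qed

\medskip
\noindent\emph{Proof of Corollary~\ref{cor_gen}.}
By~\cite{VZ71}, $n+1$ generators suffice. At least $n$ are needed. This is clear for $n=1$. For $n>1$, the polyhedron contains an $(n-1)$-sphere, and $n-1$ generators would embed this sphere in $\C^{n-1}$ as a polynomially convex set, contrary to Lemma~\ref{lem_morse}.

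If $n$ generators exist, then $H^n(X;\Z)=0$ by the same lemma. The converse is Theorem~\ref{thm_main} when $n\geq3$. When $n=1$, the graph $X$ is a forest. It embeds in $\C$ with empty interior and connected complement, and Lavrentiev's theorem applies.
\qed

\section{Proof of Proposition~\ref{prop_two}}\label{sec_two}

We use the following case of Whitehead's conjecture.

\begin{theorem}[\cite{BIKM}]\label{thm_wh}
Every connected subcomplex of a contractible $2$-dimensional CW complex is aspherical.
\end{theorem}

Let $K\subset\C^2$ be polynomially convex and homeomorphic to a connected compact polyhedron. Then $K$ is a neighbourhood retract. Apply Lemma~\ref{lem_morse} with $\Omega=\C^2$, and take $W$ so small that it retracts onto $K$. Being strictly pseudoconvex, $W$ is homotopy equivalent to a finite complex of dimension at most $2$. By the lemma, this complex becomes contractible after cells of dimension at most $2$ are attached. Theorem~\ref{thm_wh} shows that the components of $W$ are aspherical, and hence so is the retract $K$.

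For the last assertion, let $X$ be the presentation complex of
\[
\langle x,y\mid x^3=(xy)^2,\ y^5=(xy)^2\rangle .
\]
The matrix of exponent sums has determinant $-1$, so $X$ is acyclic. Its fundamental group is the binary icosahedral group, of order $120$. A finite-dimensional aspherical complex has torsion-free fundamental group, so $X$ is not aspherical. Therefore $\cont(X)$ does not have two generators.
\qed

\section{Proof of Theorem~\ref{thm_rigid}}\label{sec_rigid}

Write the points of $S^{n-1}$ as $u=(w,x)\in\C\times\R^{n-2}$. The map $d(w,x)=(w^2/|w|,x)$, extended continuously to $w=0$, has degree two. Let
\[
T=S^{n-1}\times[0,1]\big/\,(u,1)\sim(d(u),0)
\]
be its mapping torus. (This homotopy type appears, for another purpose, in~\cite[Proposition~1.3]{CE15}.) Since $d$ is semialgebraic, $T$ is a compact polyhedron. Define
\[
e_0:T\to S^1\times\R^n\times\C,\qquad e_0(u,s)=\big(e^{2\pi is},\ (1-s)u+s\,d(u),\ s(1-s)w\big).
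\]
This is an embedding: for $0<s<1$, the last entry determines $w$ and the middle entry determines $x$. As $n+2\leq2n-1$, an affine map of the last two factors turns $e_0$ into an embedding
\[
e:T\to S^1\times\{y\in\R^{2n-1}:1<|y|<2\}.
\]
We identify $S^1\times\R^{2n-1}$ with the pseudoconvex domain $\Omega=(\C\setminus\{0\})\times\C^{n-1}$.

By the Wang sequence, $H^n(T;\Z)$ is the cokernel of multiplication by $1-2$ on $\Z$, so it vanishes. For a complex local system $\loc$ of rank one on $S^1$, pulled back to $T$, the group $H^n(T;\loc)$ is the cokernel of multiplication by $1-2\mu$ on $\C$. Here $\mu$ is the monodromy along the suitably oriented circle. We fix $\loc$ with $\mu=\frac12$, so that $H^n(T;\loc)\cong\C$.

To prove (1), note that an embedding $e'$ close to $e$ is homotopic to $e$ in $\Omega$. Hence $\check H^n(e'(T);\loc)\cong\C$, while $H^n(\Omega;\loc)=0$. By Lemma~\ref{lem_morse}, $e'(T)$ is not polynomially convex.

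To prove (2), let $T_k$ be the image of $e(T)$ under $(\zeta,y)\mapsto(\zeta,2^{-k}y)$, and let
\[
X=(S^1\times\{0\})\cup T_1\cup T_2\cup\cdots .
\]
This is a compact set of dimension $n$, and the listed sets are its components. It is the inverse limit of the polyhedra $(S^1\times\{0\})\cup T_1\cup\dots\cup T_k$, under the maps that project the last component to the circle. These polyhedra have $H^n(\,\cdot\,;\Z)=0$. So $\check H^n(X;\Z)=0$, and Theorem~\ref{thm_main} applies to every finite union of components. On the other hand, each $T_k$ is open and closed in $X$, so $\check H^n(X;\loc)$ is infinite-dimensional.

Suppose that $X$ is homeomorphic to a polynomially convex set $K\subset\C^n$. The corresponding map $K\to S^1$ extends to a small neighbourhood $W$ as in Lemma~\ref{lem_morse}, and so does $\loc$. Applying that lemma to the interior of $W$, we see that $\check H^n(K;\loc)$ is a quotient of the finite-dimensional space $H^n(W;\loc)$. This is a contradiction.
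\qed

\section{Appendix: Proof of Lemma~\ref{lem_leg}}\label{sec_app}

Versions of Murphy's theorem with $\cont^0$-control are discussed in~\cite[Chapter~7]{CE12} and by Nakamura~\cite{Na21}. We derive the control that we need from the theorem without control, by a fragmentation argument. The following three facts hold in contact manifolds of dimension at least five; see~\cite{Mu12}, \cite[Chapter~7]{CE12} and~\cite[Section~2]{EM13}.

\begin{itemize}
\item[(H1)] (Existence.) A formal Legendrian embedding of a closed manifold that is genuine near a closed set $F$ is joined to a genuine one by an arbitrarily $\cont^0$-small formal isotopy, constant near $F$.
\item[(H2)] (Stabilization.) Let $U$ be a neighbourhood of a point of an embedded Legendrian. A formal isotopy that takes place in $U$ changes the embedding to a Legendrian one with a loose chart in $U$.
\item[(H3)] (Murphy's theorem.) If two proper loose Legendrian embeddings of a connected manifold are joined by a compactly supported formal isotopy, then they are joined by a compactly supported Legendrian isotopy.
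\end{itemize}

Let $\G$ be the set of pairs $\gamma=(\Phi,\Theta^s)$, where $\Phi$ is a diffeomorphism of $M$ and $\Theta^s$, $s\in[0,1]$, are automorphisms of $TM$ over $\Phi$, such that $\Theta^0=d\Phi$ and $\Theta^1$ preserves $\xi$ with its conformal symplectic structure. This is a group under composition. It acts on formal Legendrian embeddings by $\gamma(f,F^s)=(\Phi f,\Theta^sF^s)$. The support of $\gamma$ is the closure of the set where $\Phi$ or some $\Theta^s$ differs from the identity.

We will use the following form of isotopy extension.

\begin{itemize}
\item[($*$)] Let $(e_t,F^s_t)$, $t\in[0,1]$, be a formal isotopy of $\Lambda$ that is constant near a closed set $F$. Let $E\subset\Lambda$ be compact, and let $O\subset M$ be an open set containing all $e_t(E)$. Then there is a path $\gamma_t$ in $\G$, starting at the identity and supported in a compact subset of $O$, such that $\gamma_te_0=e_t$ near $E\cup F$ as formal embeddings.
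\end{itemize}
Indeed, extend the velocity of $e_t$ to a vector field on $M$, and multiply it by a cutoff function supported in $O$ that equals $1$ near $\bigcup e_t(E)$. Its flow is $\Phi_t$. The maps $\Theta^s_t$ are then found by homotopy lifting and extension, first for $s=1$ and then for all $s$. This is possible because linear automorphisms act transitively on monomorphisms, and those preserving $\xi$ with its conformal symplectic structure act transitively on Lagrangian monomorphisms.

A \emph{$\delta$-layer} is the endpoint of a path in $\G$ that starts at the identity and is supported in a finite union of disjoint compact sets of diameter at most $\delta$. We call these sets its \emph{pieces}. A layer is the commuting product of its restrictions to the pieces. An element of $\G$ is \emph{$(N,\delta)$-fine} if it is given as a product of $N$ such layers. It then moves points by at most $N\delta$, and its inverse is also $(N,\delta)$-fine.

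Since $\dim\Lambda=n-1$, there are $n$ finite families of arbitrarily small compact subsets of $\Lambda$, such that the sets in each family are disjoint and the interiors of all the sets cover $\Lambda$. We call this a \emph{coloured cover}.

\smallskip
\noindent\emph{Step 1. Let $e$ be a formal Legendrian embedding that is genuine outside a compact set $Z\subset\Lambda$. For every open $O\supset e(Z)$ and every $\delta>0$, there is an $(n,\delta)$-fine $\kappa$, with pieces in $O$, such that $\kappa e$ is genuine.}

Take a coloured cover whose sets have images of diameter less than $r$, and keep only the sets that meet $Z$. Let $F_0$ be the complement of the union of their interiors. Let $F_k$ be the union of $F_0$ and the sets of the first $k$ families. Suppose that, after $k-1$ layers have been applied, the embedding is genuine near $F_{k-1}$.

Apply (H1) relative to $F_{k-1}$, with an isotopy so small that the traces of the sets in the $k$-th family are disjoint. By ($*$), there is a layer, with pieces close to these traces, that makes the embedding genuine near $F_k$. After $n$ steps it is genuine everywhere. The diameters of the pieces, and their distances from $e(Z)$, are bounded by a multiple of $r$ that depends only on $n$. So it suffices to take $r$ small.

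\smallskip
\noindent\emph{Step 2. Let $\tau\in(0,1]$ and $\delta>0$. For all $t,t'$ close enough to $\tau$, we have $f_{t'}=\gamma f_t$ with $\gamma$ an $(n,\delta)$-fine element.}

A partition of unity for a sufficiently fine coloured cover gives functions $0=\chi_0\leq\chi_1\leq\dots\leq\chi_n=1$, with $\chi_k-\chi_{k-1}$ supported in the interiors of the sets of the $k$-th family. For a convex combination $\chi$ of these functions, put $t(x)=t+\chi(x)(t'-t)$, and define
\[
f^\chi(x)=f_{t(x)}(x),\qquad F^{\chi,s}=F^s_{t(x)}+(1-s)(t'-t)\,\dot f_{t(x)}\otimes d\chi .
\]
When $t$ and $t'$ are close to $\tau$, these are formal Legendrian embeddings. Linear interpolation from $\chi_{k-1}$ to $\chi_k$ gives a formal isotopy supported in the sets of the $k$-th family, with small disjoint traces. By ($*$), it is induced by one $\delta$-layer.

\smallskip
\noindent\emph{Step 3. Let $f:\Lambda\to M$ be an embedding, $\eps>0$ and $N\geq1$. There are $\delta>0$ and finitely many open sets $B_k\subset M$, each meeting $f(\Lambda)$, with the following property. Suppose that $g$ and $g'$ are Legendrian embeddings $\delta$-close to $f$, that both have a loose chart in every $B_k$, and that $g'=\gamma g$ for an $(N,\delta)$-fine $\gamma$. Then $g$ and $g'$ are joined by a Legendrian isotopy that stays $\eps$-close to $f$.}

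Let $E_1,\dots,E_m$ be the top simplices of a fine triangulation of $\Lambda$, and let $D_k$ be a small connected open neighbourhood of $E_k$. Fix a thin closed tubular neighbourhood of $f(\Lambda)$, and let $Q_k$ be its part over $f(E_k)$. We may assume that $Q_k\cup f(\overline{D_k})$ lies in an open ball $U_k$ of diameter less than $\eps$. Let $B_k\subset Q_k$ be a small open ball about the image of an interior point of $E_k$, at positive distance from the other $Q_l$.

Write $Q_k^\eta$ for the closed $\eta$-neighbourhood of $Q_k$. Choose $\eta\in(0,\eps)$ so that $Q_k^\eta\subset U_k$, that $Q_k^\eta\cap B_l=\emptyset$ for $l\neq k$, and that every map $e$ which is $\eta$-close to $f$ satisfies
\begin{equation}\label{eq_close}
e(\Lambda)\subset\textstyle\bigcup_l Q_l,\qquad e(D_k)\subset U_k,\qquad e(\Lambda\setminus D_k)\cap Q_k^\eta=\emptyset .
\end{equation}

Set $N_k=N+kn$, $\delta_0=\delta$ and $\delta_k=(2N_{k-1}+1)\delta_{k-1}$. Starting with $g^0=g$ and $\gamma^0=\gamma$, we construct Legendrian embeddings $g^k$ and $(N_k,\delta_k)$-fine elements $\gamma^k$, $1\leq k\leq m$, such that
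\begin{itemize}
\item $g'=\gamma^kg^k$, and the pieces of $\gamma^k$ miss $Q_1\cup\dots\cup Q_k$;
\item $g^k$ is obtained from $g^{k-1}$ by an $(N_k,\delta_k)$-fine element with pieces in $Q_k^\eta$.
\end{itemize}
We take $\delta$ so small that $\delta+\sum_{k=1}^m(N_k+1)\delta_k<\eta$. Then all the $g^k$ will be $\eta$-close to $f$.

Suppose that $\gamma^{k-1}=\lambda_\nu\cdots\lambda_1$ is given, with $\nu=N_{k-1}$. Write each layer as $\lambda_i=\lambda_i''\lambda_i'$, where $\lambda_i'$ consists of the pieces at distance at most $\nu\delta_{k-1}$ from $Q_k$, and $\lambda_i''$ of the others. Put $\theta=\lambda_\nu'\cdots\lambda_1'$ and $\theta_i=\lambda_\nu'\cdots\lambda_{i+1}'$, so that $\theta_\nu$ is the identity. Then
\[
\gamma^{k-1}\theta^{-1}=(\theta_\nu\lambda_\nu''\theta_\nu^{-1})\cdots(\theta_1\lambda_1''\theta_1^{-1}).
\]
Each $\theta_i$ moves points by at most $\nu\delta_{k-1}$, and is the identity near $Q_1\cup\dots\cup Q_{k-1}$. So this product is $(\nu,\delta_k)$-fine, and its pieces miss $Q_1\cup\dots\cup Q_k$.

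The formal embedding $\theta g^{k-1}$ agrees with $g^{k-1}$ where its image is outside the pieces of $\theta$. It agrees with $g'$ where its image is outside the pieces of $\gamma^{k-1}\theta^{-1}$. It is therefore genuine outside the preimage of a compact subset of
\[
O=\operatorname{int}Q_k^\eta\setminus(Q_1\cup\dots\cup Q_k).
\]
Step~1 gives an $(n,\delta_k)$-fine $\kappa$, with pieces in $O$, for which $g^k=\kappa\theta g^{k-1}$ is genuine. Setting $\gamma^k=\gamma^{k-1}\theta^{-1}\kappa^{-1}$ completes the induction. The pieces of $\gamma^m$ miss $g'(\Lambda)$, so $g^m=g'$.

It remains to join $g^{k-1}$ to $g^k$. By \eqref{eq_close}, they agree outside a compact subset of $D_k$, and they embed $D_k$ properly in
\[
U=U_k\setminus g^{k-1}(\Lambda\setminus D_k).
\]
They are joined by a compactly supported formal isotopy in $U$, since $Q_k^\eta\subset U$. Inside $B_k$, the embedding $g^{k-1}$ coincides with $g$, and $g^k$ coincides with $g'$. So both are loose in $U$. By (H3), they are joined by a compactly supported Legendrian isotopy of $D_k$ in $U$. Extended by the constant isotopy, it is a Legendrian isotopy of $\Lambda$. It stays $\eps$-close to $f$, because $f(D_k)\subset U_k$ and $U_k$ has diameter less than $\eps$.

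\smallskip
\noindent\emph{Step 4. Conclusion.}
For each $\tau\in(0,1]$, apply Step~3 to $f_\tau$ with $\eps=\tau$ and $N=3n+2$. This gives $\delta(\tau)<\tau$ and sets $B_k(\tau)$. Choose an interval $I(\tau)\subset(\tau/2,2\tau)$ about $\tau$, open in $(0,1]$, on which
\begin{itemize}
\item $f_t$ is $\delta(\tau)/2$-close to $f_\tau$,
\item $f_t(\Lambda)$ meets every $B_k(\tau)$, and
\item the conclusion of Step~2 holds with $\delta=\delta(\tau)$.
\end{itemize}
There is a sequence $1=t_1>t_2>\cdots$ tending to $0$ such that each $[t_{i+1},t_i]$ lies in some $I(\tau_i)$.

By Step~1, followed by (H2) and ($*$), we can turn $f_{t_i}$ into a loose Legendrian embedding $g_{t_i}$ by an $(n+1,\delta')$-fine element, with $\delta'$ as small as we wish. We can arrange that $g_{t_i}$ has a loose chart in each $B_k(\tau_i)$ and, if $i>1$, in each $B_k(\tau_{i-1})$. We take $2(n+1)\delta'$ smaller than $\delta(\tau_i)$ and, if $i>1$, than $\delta(\tau_{i-1})$.

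Then $g_{t_i}$ and $g_{t_{i+1}}$ are $\delta(\tau_i)$-close to $f_{\tau_i}$, and they differ by a $(3n+2,\delta(\tau_i))$-fine element. Step~3 joins them by a Legendrian isotopy $g_t$, $t\in[t_{i+1},t_i]$, which we make constant near both ends. These isotopies form a smooth family on $(0,1]$. On $[t_{i+1},t_i]$, we have $\dist(g_t,f_t)\leq2\tau_i\leq4t$. This proves Lemma~\ref{lem_leg}.
\qed

\begin{thebibliography}{99}

\bibitem{AN62}
A.~Andreotti and R.~Narasimhan.
\newblock A topological property of Runge pairs.
\newblock {\em Ann. of Math. (2)}, 76:499--509, 1962.

\bibitem{ASW25}
L.~Arosio, H.~Samuelsson Kalm, and E.~F. Wold.
\newblock The polynomially convex embedding dimension of real manifolds of dimension $\leq 11$.
\newblock arXiv:2503.19765, 2025.

\bibitem{BIKM}
Bartholdi, Ionin, Kuzminskiy, and Mikhailov.
\newblock On the Whitehead asphericity conjecture.
\newblock arXiv:2612.22493, 2026.

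\bibitem{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy.
\newblock {\em Real algebraic geometry}.
\newblock Springer, 1998.

\bibitem{Br61}
A.~Browder.
\newblock Cohomology of maximal ideal spaces.
\newblock {\em Bull. Amer. Math. Soc.}, 67:515--516, 1961.

\bibitem{CE12}
K.~Cieliebak and Y.~Eliashberg.
\newblock {\em From Stein to Weinstein and back: symplectic geometry of affine complex manifolds}.
\newblock American Mathematical Society, 2012.

\bibitem{CE15}
K.~Cieliebak and Y.~Eliashberg.
\newblock The topology of rationally and polynomially convex domains.
\newblock {\em Invent. Math.}, 199:215--238, 2015.

\bibitem{EM13}
Y.~Eliashberg and E.~Murphy.
\newblock Lagrangian caps.
\newblock {\em Geom. Funct. Anal.}, 23:1483--1514, 2013.

\bibitem{Fo94}
F.~Forstneri\v c.
\newblock Complements of Runge domains and holomorphic hulls.
\newblock {\em Michigan Math. J.}, 41:297--308, 1994.

\bibitem{Ge08}
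H.~Geiges.
\newblock {\em An introduction to contact topology}.
\newblock Cambridge University Press, 2008.

\bibitem{GS17}
P.~Gupta and R.~Shafikov.
\newblock Polynomially convex embeddings of even-dimensional compact manifolds.
\newblock arXiv:1709.00059, 2017.

\bibitem{GS25}
P.~Gupta and R.~Shafikov.
\newblock Polynomially convex embeddings and CR singularities of real manifolds.
\newblock arXiv:2504.01895, 2025.

\bibitem{HW68}
L.~H\"ormander and J.~Wermer.
\newblock Uniform approximation on compact sets in $\C^n$.
\newblock {\em Math. Scand.}, 23:5--21, 1968.

\bibitem{MZ13}
S.~A. Melikhov and J.~Zaj\k ac.
\newblock Contractible polyhedra in products of trees and absolute retracts in products of dendrites.
\newblock {\em Proc. Amer. Math. Soc.}, 141:1827--1842, 2013.

\bibitem{Mi68}
J.~Milnor.
\newblock {\em Singular points of complex hypersurfaces}.
\newblock Princeton University Press, 1968.

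\bibitem{Mu12}
E.~Murphy.
\newblock Loose Legendrian embeddings in high dimensional contact manifolds.
\newblock arXiv:1201.2245, 2012.

\bibitem{Na21}
L.~Nakamura.
\newblock Small energy isotopies of loose Legendrian submanifolds.
\newblock arXiv:2105.05970, 2021.

\bibitem{OPW84}
A.~G. O'Farrell, K.~J. Preskenis, and D.~Walsh.
\newblock Holomorphic approximation in Lipschitz norms.
\newblock {\em Contemp. Math.}, 32:187--194, 1984.

\bibitem{Ro06}
J.-P. Rosay.
\newblock Polynomial convexity and Rossi's local maximum principle.
\newblock {\em Michigan Math. J.}, 54:427--438, 2006.

\bibitem{Ru78}
W.~Rudin.
\newblock Peak-interpolation sets of class $C^1$.
\newblock {\em Pacific J. Math.}, 75:267--279, 1978.

\bibitem{St07}
E.~L. Stout.
\newblock {\em Polynomial convexity}.
\newblock Birkh\"auser, 2007.

\bibitem{VZ71}
D.~G. Vodovoz and M.~G. Zaidenberg.
\newblock On the number of generators in the algebra of continuous functions.
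\newblock {\em Math. Notes}, 10:746--748, 1971.

\end{thebibliography}

\end{document}
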